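\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{On Quantum Cohomology and the Hard Lefschetz Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hard Lefschetz theorem and the Hodge-Riemann relations for
every closed monotone symplectic manifold which carries a Hamiltonian circle
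action with isolated fixed points. They hold also for every symplectic form
deformation equivalent to the monotone one.
This answers, in the monotone case and in all dimensions, a question of
Karshon on the Lefschetz property and a question of Tolman on the
unimodality of the Betti numbers.
Brylinski's conjecture and the log-concavity of the Duistermaat-Heckman
function follow for these manifolds.
The proof applies Mochizuki's theory of harmonic bundles to a flat
connection made from equivariant quantum cohomology.
\end{abstract}
\maketitle
\footnotetext[1]{2020 {\em Mathematics Subject Classification}:
53D20, 53D45, 14D07}

The hard Lefschetz theorem fails on many closed symplectic manifolds, and it
is an old hope that quantum deformations of cohomology can make up for the
missing Hodge theory.
See Brylinski \cite{Bry} and Mathieu \cite{Mat} for the classical problem,
and Katzarkov-Kontsevich-Pantev \cite{KKP} for the Hodge theory expected of
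quantum cohomology.
Cao-Zhou \cite{Cao-Zho} deformed the ordinary and the equivariant de Rham
complex, and stated a Lefschetz theorem for the deformed cohomology of an
arbitrary symplectic manifold.
A statement of that generality cannot imply the classical theorem.
In this paper we show that the deformation by equivariant Gromov-Witten
invariants does imply it for a natural class of symplectic manifolds.

Let $(M, \omega)$ be a closed connected symplectic manifold of dimension
$2n$ with a Hamiltonian circle action whose fixed points are isolated.
There need not be an invariant K\"{a}hler structure (Tolman \cite{Tol}).
Karshon asked whether $[\omega]$ nevertheless has the hard Lefschetz
property, and Tolman asked whether at least the even Betti numbers are
unimodal (\cite{JHKLM}, Problems 4.2 and 4.3).
Unimodality was proved in dimension $8$ by Cho-Kim \cite{Cho-Kim1} and
recently in dimension $10$ by Cho \cite{Cho}.
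For the Lefschetz property of six-dimensional GKM manifolds,
see Cho-Kim \cite{Cho-Kim2}.

We assume that $M$ is {\em monotone}, i.e., $[\omega] = c_1(M)$ after
rescaling. For all $n$, we prove the following:
\begin{enumerate}
\item For $2j \leq n$, the map
$[\omega]^{n-2j}: H^{2j}(M; \bR) \rightarrow H^{2n-2j}(M; \bR)$ is an
isomorphism, and the Hodge-Riemann relations hold (Theorem \ref{Thm:HL}).
There is no cohomology in odd degrees.
\item The Betti numbers satisfy
$b_0 \leq b_2 \leq \cdots \leq b_{2[n/2]}$ (Theorem \ref{Thm:HL}).
\item Statement (1) holds for every symplectic form, invariant or not, which
is deformation equivalent to $\omega$ (Theorem \ref{Thm:deform}).
\item Every cohomology class has a symplectically harmonic representative,
and the Duistermaat-Heckman function is log-concave
(Theorems \ref{Thm:harmonic} and \ref{Thm:DH}).
\end{enumerate}
Monotonicity serves only to make certain generating series polynomial.
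We do not settle the two questions without it.

The argument is motivated by the bundle $S^{2k-1} \times_{S^1} M$ over
$\bC\bP^{k-1}$.
For large $k$, Morse theory gives the Hodge-Riemann relations for one class
on this bundle.
To reach $M$ one has to enlarge the base indefinitely, and to know that the
Lefschetz property is not lost on the way.
Continuity arguments of this kind are familiar from McMullen \cite{McM} and
de Cataldo-Migliorini \cite{dC-Mig}.
Our new step is to realize the classes in question as residues of an
algebraic flat connection, and to prove that this connection is semisimple.
A theorem of Mochizuki then shows that their Jordan type cannot change.
The connection is suggested by the Fourier duality of Teleman \cite{Tel} and
Iritani \cite{Iri3} between equivariant quantum cohomology and the quantum
cohomology of a quotient.
In the opposite direction, Iritani \cite{Iri1} used the Hodge-Riemann
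relations of a projective variety to obtain a positive metric on its quantum
cohomology.

Three results come from earlier work: the Descent Lemma
(Lemma \ref{Lem:descent}), the formula for the shift operator
(Theorem \ref{Thm:shift}), and Mochizuki's theorem
(Theorem \ref{Thm:Mochizuki}). We state each where it is needed.

\vspace{.2in}

\noindent {\bf 1. Lefschetz algebras}.
Let $A = A^0 \oplus \cdots \oplus A^N$ be a finite dimensional commutative
graded real algebra, with a linear form $\int$ on $A^N$ such that
$\int xx'$ is a perfect pairing.
For $\xi \in A^1$ and $2j \leq N$, set
$$B_j(x, x') = \int x x' \xi^{N-2j}, \qquad x, x' \in A^j.$$
We call $\xi$ a {\em Lefschetz element} if every $B_j$ is nondegenerate.
We call it a {\em polarization} if, in addition, $(-1)^jB_j$ is positive
definite on the primitive part $A^j \cap \Ker \xi^{N-2j+1}$ for every $j$.
These inequalities are the Hodge-Riemann relations.
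By the Lefschetz decomposition, a Lefschetz element is a polarization if and
only if
\begin{eqnarray} \label{signature}
\text{signature of } B_j = \sum_{i \leq j} (-1)^i (\dim A^i - \dim A^{i-1})
\end{eqnarray}
for all $2j \leq N$.
Hence a connected set of Lefschetz elements which contains one polarization
consists of polarizations.

Recall that the {\em weight filtration} of a nilpotent operator $\xi$ is the
unique finite increasing filtration $W(\xi)$ such that
$\xi W_l \subset W_{l-2}$ and $\xi^l: \Gr^W_l \rightarrow \Gr^W_{-l}$ is
bijective for $l \geq 0$.
Thus $\xi \in A^1$ is a Lefschetz element if and only if $W(\xi)$ is the
{\em degree filtration} $W_l = \oplus_{N - 2j \leq l} A^j$.

The next statement is the Descent Lemma of Cattani-Kaplan-Schmid \cite{CKS};
see Cattani \cite{Cat}, $\S 3$, for a formulation close to ours.

\begin{Lemma} \label{Lem:descent}
Let $C \subset A^1$ be an open convex cone of polarizations, and let
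$\ell \neq 0$ lie in its closure.
Then every element of $C$ is a polarization of the algebra $A/\Ann(\ell)$,
with the linear form $x \mapsto \int \ell x$ in degree $N-1$.
\end{Lemma}

\vspace{.2in}

\noindent {\bf 2. Truncated equivariant cohomology}.
From now on $(M, \omega)$ is as in the introduction, and $n \geq 1$.
Fix an invariant compatible almost complex structure $J$.
Let $P$ be the fixed point set.
For $p \in P$, denote by $e_p$ the product of the weights of $T_pM$ and by
$i(p)$ the number of negative weights. The sign of $e_p$ is $(-1)^{i(p)}$.

Let $R = H^*_{S^1}(M; \bR)$, graded by $R^j = H^{2j}_{S^1}(M; \bR)$.
It is a free module over $H^*_{S^1}(pt; \bR) = \bR[\lambda]$, and
$R/\lambda R = H^*(M; \bR)$.
Restriction $f \mapsto (f_p)_{p \in P}$ to the fixed points identifies
$R \otimes_{\bR[\lambda]} \bR(\lambda)$ with $\bR(\lambda)^P$, and the
equivariant Poincar\'{e} pairing is
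\begin{eqnarray} \label{pairing}
(f, g) = \int_M fg = \sum_{p \in P} \frac{f_p \, g_p}{e_p \lambda^n}.
\end{eqnarray}
For $k \geq 1$, set
$$A_k = R/\lambda^k R = H^*(S^{2k-1} \times_{S^1} M; \bR).$$
This is an algebra as in $\S 1$, with $N = n + k - 1$.
Its linear form takes the coefficient of $\lambda^{k-1}$ in $\int_M$.
We have $A_1 = H^*(M; \bR)$, and $A_k/\Ann(\lambda) = A_{k-1}$ for
$k \geq 2$, compatibly with the linear forms.

Let $\xi \in R^1$ be an equivariant extension of the class of an invariant
symplectic form which tames $J$.
Then $\xi_p = \mu(p) \lambda$, where $\mu$ is a moment map, and $-\mu$ has
Morse index $2i(p)$ at $p$.
By Kirwan \cite{Kir}, $R$ has a basis $\alpha^p \in R^{i(p)}$, $p \in P$,
over $\bR[\lambda]$ such that
\begin{eqnarray} \label{triangular}
\alpha^p_p \neq 0, \qquad
\alpha^p_q = 0 \quad \text{if } q \neq p \text{ and } \mu(q) \geq \mu(p).
\end{eqnarray}

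\begin{Lemma} \label{Lem:large}
If $\mu > 0$, then $\xi$ is a polarization of $A_k$ for all sufficiently
large $k$.
\end{Lemma}

\begin{proof}
Let $k \geq n$ and $2j \leq N$. Then $j < k$, so $A_k^j = R^j$, with the
basis $\lambda^{j - i(p)} \alpha^p$, $i(p) \leq j$.
The right side of (\ref{signature}) is therefore
$\sum_{i(p) \leq j} (-1)^{i(p)}$.
Put $\lambda = 1$ and $K = N - 2j$. By (\ref{pairing}),
$$B_j(f, g) = \sum_{q \in P} \frac{\mu(q)^K}{e_q} f_q g_q.$$
If $j \geq n$, then $R^j = \bR^P$, and this diagonal form is nondegenerate
with the required signature.
If $j < n$, then $K \rightarrow \infty$ with $k$.
In the basis $\mu(p)^{-K/2} \alpha^p$, the entries of $B_j$ are
$$\sum_{q \in P} \frac{\alpha^p_q \, \alpha^{p'}_q}{e_q}
\left( \frac{\mu(q)^2}{\mu(p) \mu(p')} \right)^{K/2}.$$
By (\ref{triangular}), every term tends to zero, except when $q = p = p'$.
So the matrix converges to an invertible diagonal matrix with the signs
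$(-1)^{i(p)}$. There are only $n$ such values of $j$, and the lemma follows.
\end{proof}

\vspace{.2in}

\noindent {\bf 3. Equivariant quantum cohomology}.
Let $r = b_2(M)$. Invariant closed forms near $\omega$ tame $J$.
Hence there are invariant symplectic forms $\omega_1, \cdots, \omega_r$
taming $J$, whose classes are integral, form a basis of $H^2(M; \bQ)$, and
have $[\omega]$ as a linear combination with positive coefficients.
Choose integral equivariant extensions $\eta_1, \cdots, \eta_r \in R^1$, and
write $(\eta_a)_p = m_a(p) \lambda$.
After adding multiples of $\lambda$, we may assume that all the integers
$m_a(p)$ are nonnegative.
For $d \in H_2(M; \bZ)$ and $p \in P$, set
$$Q^d = \prod_a Q_a^{\omega_a(d)}, \qquad Q^{m(p)} = \prod_a Q_a^{m_a(p)}.$$

We use the equivariant Gromov-Witten invariants of genus zero.
For Hamiltonian actions on closed symplectic manifolds, their construction,
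the Kontsevich-Manin axioms and the virtual localization formula are in
Hirschi \cite{Hir}.
The {\em quantum product} is defined by
$$(\alpha * \beta, \gamma) =
\sum_d Q^d \langle \alpha, \beta, \gamma \rangle_d.$$
The invariant on the right is a homogeneous polynomial in $\lambda$ of degree
$\deg \alpha + \deg \beta + \deg \gamma - n - c_1(d)$.
Since $c_1(d) = \omega(d)$, Gromov compactness shows that the sum is finite.
So $*$ is a product on $R[Q] = R[Q_1, \cdots, Q_r]$, and it reduces to the
cup product at $Q = 0$.

Let $z$ be a further variable, and set
$$\nabla_a = z Q_a \partial_{Q_a} + \eta_a *, \qquad
\theta_a = z Q_a \partial_{Q_a} + \eta_a \cup.$$
Givental's fundamental solution $L = L(z)$ is given by
$$(L \alpha, \beta) = (\alpha, \beta) + \sum_{d \neq 0} Q^d
\Big\langle \alpha, \frac{\beta}{z - \psi} \Big\rangle_d.$$
It satisfies (Givental \cite{Giv}; see also \cite{Iri2})
\begin{eqnarray} \label{fundamental}
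L \nabla_a = \theta_a L, \qquad
(L(z) \alpha, L(-z) \beta) = (\alpha, \beta).
\end{eqnarray}
The first identity shows that the $\nabla_a$ commute.
It also determines the coefficients of $L$ recursively.
They are real rational functions, whose denominators are products of linear
forms in $\lambda$ and $z$.

For $p \in P$, let $w$ run over the weights of $T_pM$, and set
$$\Delta_p(\lambda, z) =
\frac{\prod_{w < 0} \prod_{c = w+1}^{0} (w \lambda + c z)}
{\prod_{w > 0} \prod_{c = 1}^{w} (w \lambda + c z)}.$$
Define the {\em classical shift operator} $\cS$ by
$$(\cS f)_p(\lambda) = Q^{m(p)} \Delta_p(\lambda, z) f_p(\lambda + z).$$
It commutes with every $\theta_a$, and
$\cS \lambda = (\lambda + z) \cS$.
Hence the {\em shift operator} $\bS = L^{-1} \cS L$ satisfies
\begin{eqnarray} \label{commute}
\bS \nabla_a = \nabla_a \bS, \qquad \bS \lambda = (\lambda + z) \bS.
\end{eqnarray}

\begin{Theorem} \label{Thm:shift}
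The operator $\bS$ maps $R[z, Q]$ to itself, and it is bijective on
$R[z, Q^{\pm 1}]$.
\end{Theorem}

The operator $\bS$ is an equivariant form of Seidel's map \cite{Sei}.
For algebraic varieties, its expression through $L$ and $\cS$ is found in
Maulik-Okounkov \cite{Mau-Oko} and Iritani \cite{Iri2}, Theorem 3.14.
For symplectic constructions of $\bS$, see Liebenschutz-Jones \cite{Lie} and
Gonz\'{a}lez-Mak-Pomerleano \cite{GMP}.
Iritani's proof is a computation by virtual localization, and we repeat it
in our setting.

\begin{proof}
Let $E \rightarrow \bC\bP^1$ be the bundle with fiber $M$ clutched by the
action, in such a way that the constant section $\sigma_p$ through $p$ has
normal bundle $\oplus_w {\mathcal O}(w)$.
It is a closed Hamiltonian $T^2$-manifold, the second circle rotating the
base. Give it the almost complex structure induced by $J$.
Let $\iota', \iota'': M \rightarrow E$ be the two invariant fibers.
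On them the equivariant parameter of $M$ is $\lambda + z$ and $\lambda$, and
the weight of the base is $z$ and $-z$, respectively.
The class $\eta_a$ induces a class on $E$ of degree $m_a(p)$ on $\sigma_p$.
This defines $Q^{\sigma}$ for every section class $\sigma$.
For homogeneous $\alpha, \beta \in R$, consider
\begin{eqnarray} \label{sections}
\sum_{\sigma} Q^{\sigma}
\langle \iota'_* \alpha, \iota''_* \beta \rangle^E_{\sigma}.
\end{eqnarray}

A $T^2$-fixed stable map in a section class consists of some $\sigma_p$ and
of fixed stable maps to the two invariant fibers, attached at its ends.
The virtual class and the virtual normal bundle split at the two nodes.
The normal bundle of $\sigma_p$ contributes
$$\frac{e(H^1(\oplus_w {\mathcal O}(w)))}{e(H^0(\oplus_w {\mathcal O}(w)))}
= \frac{\Delta_p(\lambda, z)}{e_p \lambda^n}.$$
The weights $\pm z$ of the moving automorphisms of $\sigma_p$ cancel the
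Euler classes of the normal bundles of the two fibers.
Smoothing the nodes gives the factors $1/(\pm z - \psi)$, so the maps to the
fibers add up to the localization formulas for $L(\pm z)$.
Thus (\ref{sections}) equals
$$\sum_{p \in P} \frac{Q^{m(p)} \Delta_p(\lambda, z)}{e_p \lambda^n} \,
(L(z) \alpha)_p(\lambda + z) \; (L(-z) \beta)_p(\lambda),$$
which is $(\bS \alpha, \beta)$ by (\ref{fundamental}).

Since $E$ is closed, each invariant in (\ref{sections}) is a polynomial in
$\lambda$ and $z$.
If it is nonzero, then $\sigma = \sigma_p + d$, where $d$ is a sum of classes
of $J$-holomorphic spheres in $M$.
Its degree is a constant, depending on $\alpha$, $\beta$ and $p$, minus
$c_1(d)$. As before, only finitely many $d$ occur.
No negative power of $Q_a$ occurs, because $m_a(p) \geq 0$.
The pairing on $R$ is unimodular, so $\bS$ preserves $R[z, Q]$.
Finally, $\cS^{-1}$ is the classical shift operator of the inverse action,
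so the same argument shows that $\bS^{-1}$ preserves $R[z, Q^{\pm 1}]$.
\end{proof}

\vspace{.2in}

\noindent {\bf 4. A flat connection with logarithmic poles}.
From now on we put
$$z = \sqrt{-1}.$$
Let $\cH = R \otimes_{\bR} \bC[Q]$, and let $y$ be a new variable.
For $k \geq 1$, define the $\bC[y, Q]$-module
$$\cV = \cH[y] \, / \, (\lambda^k - y \bS) \cH[y].$$
Set $\nabla_0 = z y \partial_y + \lambda$.
By (\ref{commute}), the operators $\nabla_0, \nabla_1, \cdots, \nabla_r$
commute with each other and with $\lambda^k - y\bS$. Hence they act on $\cV$.

\begin{Lemma} \label{Lem:free}
For all sufficiently large $k$, the module $\cV$ is free of finite rank over
$\bC[y, Q]$.
The operators $z^{-1} \nabla_a$, $0 \leq a \leq r$, define a flat connection
on it, with logarithmic poles and nilpotent residues along the coordinate
hyperplanes of $\bC^{r+1}$.
The fiber at the origin is $A_k \otimes \bC$, and the residues there are the
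multiplications by $\lambda/z, \eta_1/z, \cdots, \eta_r/z$.
\end{Lemma}

\begin{proof}
Filter $\cH[y]$ by the degree in $R$.
Since $R$ has finite rank over $\bR[\lambda]$, Theorem \ref{Thm:shift} and
(\ref{commute}) show that $\bS$ raises this degree by at most some $k_0$.
For $k > k_0$, the leading term of $\lambda^k - y\bS$ is the injective
operator $\lambda^k$.
Division with remainder then shows that a homogeneous basis of a complement
of $\lambda^k R$ in $R$ is a basis of $\cV$.
Setting $y = Q = 0$ gives the fiber and the residues at the origin, which are
nilpotent.
The eigenvalues of the residue of a flat logarithmic connection are constant
along each hyperplane, so the residues are nilpotent everywhere.
\end{proof}

Let $\cV^{\circ} = \cV[y^{-1}, Q^{-1}]$ be the restriction to the torus, and
let $\cH^{\circ} = \cH[Q^{-1}]$.
Let $\bK = \bC(\lambda, Q_1, \cdots, Q_r)$.
Then $\cH^{\circ} \subset \bK^P$, and the operators $\nabla_1, \cdots,
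\nabla_r$ and $\bS^{\pm 1}$ extend to $\bK^P$.
So does the bijective operator $Y = \lambda^k \bS^{-1}$, which maps
$\cH^{\circ}$ into itself.

\begin{Lemma} \label{Lem:embed}
The map $y^j f \mapsto Y^j f$, for $j \in \bZ$ and $f \in \cH^{\circ}$,
identifies $\cV^{\circ}$ with the subspace
$\cup_{j \geq 0} Y^{-j} \cH^{\circ}$ of $\bK^P$.
It takes $y$ to $Y$ and $\nabla_0$ to $\lambda$, and it commutes with $Q_a$
and $\nabla_a$ for $a \geq 1$.
\end{Lemma}

\begin{proof}
Since $\bS$ is bijective on $\cH^{\circ}$, the relations which define
$\cV^{\circ}$ say exactly that $yf = Yf$ for $f \in \cH^{\circ}$.
So the map is well defined, and every element of $\cV^{\circ}$ has the form
$y^{-j} f$ with $j \geq 0$. This gives the injectivity and the image.
From $Y \lambda = (\lambda - z) Y$ we get
$Y^j (\lambda + jz) f = \lambda Y^j f$, which is the claim about $\nabla_0$.
The rest follows from (\ref{commute}).
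\end{proof}

\vspace{.2in}

\noindent {\bf 5. Semisimplicity}.
An algebraic flat bundle is {\em semisimple} if every algebraic flat
subbundle has an algebraic flat complement.
We will find such complements by means of a Hermitian form.

Let $\widehat{\bK} = \bC(\lambda)((Q_1)) \cdots ((Q_r))$, a field containing
$\bK$.
Denote by $f \mapsto \bar{f}$ the conjugation of the complex coefficients,
which fixes $\lambda$ and $Q_a$. On $\widehat{\bK}^P$, define
$$h(f, g) = \sum_{p \in P} \frac{f_p \, \bar{g}_p}{e_p \lambda^n}.$$
Since $\bar{z} = -z$, the second identity in (\ref{fundamental}) says that
$L$ preserves $h$. Moreover,
\begin{eqnarray}
h(\nabla_a f, g) - h(f, \nabla_a g) & = & z Q_a \partial_{Q_a} h(f, g),
\qquad a \geq 1, \label{flat1} \\
h(\bS f, \bS^{-1} g)(\lambda) & = & h(f, g)(\lambda + z). \label{flat2}
\end{eqnarray}
Indeed, it suffices to check these with $\theta_a$ and $\cS$ in place of
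$\nabla_a$ and $\bS$. Then (\ref{flat1}) is clear, and (\ref{flat2}) amounts to
$$\frac{\Delta_p(\lambda, z)}{\Delta_p(\lambda + z, -z)}
= \left( \frac{\lambda}{\lambda + z} \right)^n.$$
This holds because each weight contributes the factor
$w\lambda/(w\lambda + wz)$.

Call a $\bK$-subspace of $\bK^P$ {\em stable} if it is preserved by
$\nabla_1, \cdots, \nabla_r$ and $\bS^{\pm 1}$.
By (\ref{flat1}) and (\ref{flat2}), the $h$-orthogonal space $\cN^{\perp}$ of
a stable subspace $\cN$ is stable.
The form $h$ is indefinite. Nevertheless, we have

\begin{Lemma} \label{Lem:aniso}
If $\cN$ is stable, then $\bK^P = \cN \oplus \cN^{\perp}$.
\end{Lemma}

\begin{proof}
Suppose $\cN \cap \cN^{\perp} \neq 0$, and let $Z \subset \widehat{\bK}^P$ be
the $\widehat{\bK}$-span of $L(\cN \cap \cN^{\perp})$.
Then $h$ vanishes on $Z$, and $Z$ is preserved by the diagonal operators
$\theta_a$ and $\cS$.
Choose a nonzero $f \in Z$ with as few nonzero components as possible, and
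normalize it so that $f_p = 1$ for some $p$.
The vectors
$$\theta_a f - m_a(p) \lambda f, \qquad \cS f - Q^{m(p)} \Delta_p f$$
lie in $Z$ and have fewer nonzero components. Hence they vanish.

Let $f_q \neq 0$. The vanishing of the first vectors gives
$$z Q_a \partial_{Q_a} f_q = (m_a(p) - m_a(q)) \lambda f_q.$$
The eigenvalues of $Q_a \partial_{Q_a}$ on $\widehat{\bK}$ are integers, and
$\lambda$ is an indeterminate.
So $m_a(q) = m_a(p)$ for all $a$, and $f_q \in \bC(\lambda)$.
The vanishing of the second vector now gives
$$\frac{\Delta_p(\lambda, z)}{\Delta_q(\lambda, z)}
= \frac{f_q(\lambda + z)}{f_q(\lambda)}.$$
Add the orders of vanishing of both sides over all points
$\lambda \in z\bZ$. On the right the sum is zero.
The function $\Delta_p$ has a zero of order $i(p)$ at $\lambda = 0$, a pole
of order $n - i(p)$ at $\lambda = -z$, and no other zero or pole in $z\bZ$.
Therefore $2i(p) - n = 2i(q) - n$.

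It follows that all $e_q$ with $f_q \neq 0$ have the same sign.
At a general real value of $\lambda$ we get
$\lambda^n h(f, f) = \sum_q |f_q(\lambda)|^2/e_q \neq 0$, a contradiction.
\end{proof}

As a consequence, we get:

\begin{Theorem} \label{Thm:semisimple}
The flat bundle $\cV^{\circ}$ on $(\bC^*)^{r+1}$ is semisimple.
\end{Theorem}

\begin{proof}
Regard $\cV^{\circ}$ as a subspace of $\bK^P$ by Lemma \ref{Lem:embed}.
A flat subbundle is the same as a subspace $\cU \subset \cV^{\circ}$ preserved
by $Y^{\pm 1}$, $\lambda$, and $Q_a^{\pm 1}$, $\nabla_a$ for $a \geq 1$.
The $\bK$-span $\cN$ of such a $\cU$ is stable.
Hence $\cU' = \cN^{\perp} \cap \cV^{\circ}$ is a flat subbundle, and it spans
$\cN^{\perp}$, as one sees by clearing denominators.
By Lemma \ref{Lem:aniso}, the sum $\cW = \cU + \cU'$ is direct and spans
$\bK^P$. It remains to show that $\cW = \cV^{\circ}$.

Consider the nonzero ideal
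$$I = \{ g \in \bC[\lambda, Q^{\pm 1}] : g \cH^{\circ} \subset \cW \}.$$
Since $z (Q_a \partial_{Q_a} g) f = \nabla_a(gf) - g \nabla_a f$, it is
preserved by every $Q_a \partial_{Q_a}$.
So it contains the $Q$-homogeneous components of its elements, and therefore a
nonzero polynomial $g(\lambda)$. For any such polynomial in $I$,
$$g(\lambda + z) \cH^{\circ} = \bS (g \cH^{\circ})
= Y^{-1} (\lambda^k g \cH^{\circ}) \subset \cW.$$
Thus $g(\lambda + z) - g(\lambda) \in I$.
Taking differences repeatedly, we find $1 \in I$.
Hence $\cW$ contains $\cH^{\circ}$, and so it contains every
$Y^{-j} \cH^{\circ}$.
\end{proof}

\vspace{.2in}

\noindent {\bf 6. Hard Lefschetz Theorem}.
We need the following consequence of non-abelian Hodge theory.

\begin{Theorem} (Mochizuki \cite{Moc1}, \cite{Moc2}) \label{Thm:Mochizuki}
Let $V$ be an algebraic vector bundle on $\bC^m$ with a flat algebraic
connection, which has logarithmic poles and nilpotent residues
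$N_1, \cdots, N_m$ along the coordinate hyperplanes.
No condition is imposed at infinity.
Assume that the restriction of $V$ to $(\bC^*)^m$ is semisimple. Then:
\begin{enumerate}
\item[(a)] On the fiber at the origin, the weight filtration of
$t_1 N_1 + \cdots + t_m N_m$ is the same for all real
$t_1, \cdots, t_m > 0$.
\item[(b)] The flat bundle $\Gr^{W(N_1)}$ of the restriction of $V$ to
$\{ 0 \} \times (\bC^*)^{m-1}$ is semisimple.
\end{enumerate}
\end{Theorem}

Here is how this is read off from the sources.
By \cite{Moc2}, Chapter 16, a semisimple algebraic flat bundle carries a
pluriharmonic metric adapted to its Deligne-Malgrange filtration.
Near the origin the connection is regular with unipotent monodromy.
So the harmonic bundle is tame and nilpotent there, with trivial parabolic
structure, and its canonical extension is $V$.
For such harmonic bundles, (a) is the constancy of the weight filtration on
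the positive cone proved in \cite{Moc1}.
It extends the theorem of Cattani-Kaplan \cite{Cat-Kap} on variations of Hodge
structure.
Part (b) is the semisimplicity of the graded nearby cycles of a semisimple
holonomic $D$-module (\cite{Moc2}, Chapter 19), applied to the minimal
extension of $V|_{(\bC^*)^m}$.

\begin{Theorem} (Hard Lefschetz Theorem) \label{Thm:HL}
Let $(M, \omega)$ be a closed connected monotone symplectic manifold of
dimension $2n$, with a Hamiltonian circle action whose fixed points are
isolated. Then for $2j \leq n$,
$$[\omega]^{n-2j}: H^{2j}(M; \bR) \rightarrow H^{2n-2j}(M; \bR)$$
is an isomorphism, and $(-1)^j \int_M x^2 [\omega]^{n-2j} > 0$ for every
nonzero $x \in H^{2j}(M; \bR)$ with $[\omega]^{n-2j+1} x = 0$.
In particular, $b_0 \leq b_2 \leq \cdots \leq b_{2[n/2]}$.
\end{Theorem}

\begin{proof}
Let $C \subset R^1$ be the open cone of linear combinations of
$\lambda, \eta_1, \cdots, \eta_r$ with positive coefficients.
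The class $\xi = \lambda + \eta_1 + \cdots + \eta_r \in C$ extends the class
of the symplectic form $\omega_1 + \cdots + \omega_r$, and its moment map is
positive.
Take $k \geq 2$ so large that Lemmas \ref{Lem:large} and \ref{Lem:free} apply.
Then $\xi$ is a polarization of $A_k$, so $W(\xi)$ is the degree filtration.

By Theorem \ref{Thm:semisimple}, we may apply Theorem \ref{Thm:Mochizuki}(a)
to $\cV$. Hence all elements of $C$ have the same weight filtration on $A_k$,
and they are all Lefschetz elements.
Since $C$ is connected, they are all polarizations.

The class $\lambda$ lies in the closure of $C$.
Applying Lemma \ref{Lem:descent} with $\ell = \lambda$ successively to
$A_k, A_{k-1}, \cdots, A_2$, we find that every element of $C$ is a
polarization of $A_1 = H^*(M; \bR)$.
The image of $C$ in $H^2(M; \bR)$ contains $[\omega]$.
\end{proof}

\vspace{.2in}

\noindent {\bf 7. Deformations of the symplectic form}.
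Let $D$ be the finite set of nonzero classes $d \in H_2(M; \bZ)$ which occur in
the non-equivariant quantum product of $M$. Set
$$\cK = \{ \xi \in H^2(M; \bR) : \xi(d) > 0 \text{ for all } d \in D \}.$$
This is an open convex cone.
By the deformation invariance of Gromov-Witten invariants, it contains the
class of every form joined to $\omega$ by a path of symplectic forms.

The {\em quantum connection} of $M$ is the algebraic flat connection on the
trivial bundle with fiber $H^*(M; \bC)$ over the torus $H^2(M; \bC^*)$, whose
covariant derivative along the invariant vector field $\xi \in H^2(M; \bC)$ is
$\partial_{\xi} + z^{-1} \xi *$.

\begin{Theorem} \label{Thm:deform}
For $M$ as in Theorem \ref{Thm:HL}, the quantum connection is semisimple, and
every element of $\cK$ is a polarization of $H^*(M; \bR)$.
In particular, the hard Lefschetz theorem and the Hodge-Riemann relations hold
for every symplectic form deformation equivalent to $\omega$.
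\end{Theorem}

\begin{proof}
The restriction of $\cV$ to $y = 0$, $Q \in (\bC^*)^r$ is
$\cH^{\circ}/\lambda^k \cH^{\circ}$, and the residue is $\lambda/z$.
Its weight filtration is the filtration by powers of $\lambda$, up to
numbering.
By Theorem \ref{Thm:Mochizuki}(b), the flat bundle
$\cH^{\circ}/\lambda \cH^{\circ}$ is semisimple.
This is the pull-back of the quantum connection by the isogeny
$(\bC^*)^r \rightarrow H^2(M; \bC^*)$ defined by
$[\omega_1], \cdots, [\omega_r]$.
A finite \'{e}tale cover replaces the differential Galois group by a subgroup
of finite index, so it does not affect semisimplicity.
This proves the first claim.

Any $\xi \in \cK$ is a linear combination, with positive coefficients, of
linearly independent integral classes $\xi_1, \cdots, \xi_r \in \cK$.
Pull back the quantum connection by the isogeny which they define.
The result is semisimple. Since $\xi_a(d) > 0$ for $d \in D$, it extends to
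$\bC^r$ with logarithmic poles, and its residues at the origin are the cup
products with $\xi_a/z$.
By Theorem \ref{Thm:Mochizuki}(a), the weight filtration is constant near
$\xi$. Hence it is constant on $\cK$.
As $[\omega] \in \cK$ is a polarization, so is every element of $\cK$.
\end{proof}

\vspace{.2in}

\noindent {\bf 8. Harmonic forms and the Duistermaat-Heckman function}.
Let $\delta$ be the Koszul differential of a symplectic form, the operator
which enters the differential $d - h\delta$ of Cao-Zhou \cite{Cao-Zho}.
A form $\alpha$ is {\em symplectically harmonic} if
$d\alpha = \delta\alpha = 0$.
Brylinski \cite{Bry} conjectured that every de Rham class contains such a
form. Mathieu \cite{Mat} showed that on a closed manifold this is equivalent
to the hard Lefschetz property. Therefore, we have

\begin{Theorem} \label{Thm:harmonic}
For $M$ as in Theorem \ref{Thm:HL}, Brylinski's conjecture holds for every
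symplectic form deformation equivalent to $\omega$.
\end{Theorem}

Now let $\mu$ be the moment map of $\omega$.
The {\em Duistermaat-Heckman function} is the density of the measure
$\mu_*(\omega^n/n!)$ on the interval $\mu(M)$.
It is log-concave for K\"{a}hler actions (Graham \cite{Gra}), but not for all
Hamiltonian actions (Karshon \cite{Kar}).

\begin{Theorem} \label{Thm:DH}
For $(M, \omega)$ as in Theorem \ref{Thm:HL}, the Duistermaat-Heckman functionis log-concave.
\end{Theorem}

\begin{proof}
Normalize $\omega$ and $\mu$ so that they represent the equivariant first
Chern class.
For $a > -\min \mu$ and $b > \max \mu$, let $X$ be the symplectic reduction of
$M \times \bC^{k+1} \times \bC^{k+1}$ by $T^2$ at the level
$$\pi |u|^2 = a + \mu, \qquad \pi |v|^2 = b - \mu.$$
It is a bundle with fiber $M$ over $\bC\bP^k \times \bC\bP^k$.
The reduced forms are all deformation equivalent, their classes $\xi(a, b)$
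depend affinely on $(a, b)$, and
$$\int_X e^{\xi(a, b)} =
\int_M \frac{(a + \mu)^k}{k!} \, \frac{(b - \mu)^k}{k!} \, \frac{\omega^n}{n!}.$$
When $k + 1 > \max |\mu|$, we have $\xi(k+1, k+1) = c_1(X)$.
A generic circle in $S^1 \times T^{2k+2}$ acts on $X$ in a Hamiltonian fashion
with isolated fixed points.
So every $\xi = \xi(a, b)$ is a polarization, by Theorem \ref{Thm:deform}.
With $N = n + 2k$, the Hodge-Riemann relations in degree two give
$$\Big( \int_X \xi^{N-2} x^2 \Big) \Big( \int_X \xi^N \Big)
\leq \Big( \int_X \xi^{N-1} x \Big)^2, \qquad x \in H^2(X; \bR).$$
Hence the logarithm of the volume of $X$ is concave in $(a, b)$.

Fix $\rho > \max \mu - \min \mu$, and put $a = \rho - t$, $b = \rho + t$.
We find that
$$t \mapsto \int_M (\rho^2 - (\mu - t)^2)^k \, \frac{\omega^n}{n!}$$
is log-concave on $\mu(M)$ for all large $k$.
Divide by $\int_{-\rho}^{\rho} (\rho^2 - s^2)^k ds$ and let
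$k \rightarrow \infty$.
In the interior of $\mu(M)$ these functions converge to the
Duistermaat-Heckman function, which is therefore log-concave.
\end{proof}

\end{document}
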